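\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathop{\mathbf E}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\Tr}{\mathrm{Tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{\bf Locally Computable Testers:\\ PCPs of Length $n+o(n)$ with Polylogarithmic Query Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the satisfiability of a Boolean circuit of size $n$ has a probabilistically checkable proof of $n+o(n)$ bits that is verified by reading $(\log n)^{O(1)}$ of them. For proofs of linear length, the best query complexity previously known was $n^\epsilon$.

More generally, for every 3CNF formula with $m$ clauses and every $1\le t\le m$, a satisfying assignment followed by $m/t$ extra bits can be verified with $(t\log m)^{O(1)}$ queries. The verifier also certifies that the given assignment is close to a satisfying one. For nonadaptive verifiers with this property, $\Omega(t)$ queries are necessary.

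The main tool is an encoding that can be viewed as a dense tester, in the sense of Bshouty, each of whose maps can be evaluated from a few coordinates of its argument and a few coordinates of a short sketch.
\end{abstract}

\tableofcontents

\section{Introduction}

A {\it probabilistically checkable proof} (PCP) for a circuit is a string that a randomized polynomial time verifier inspects in a few places. If the circuit is satisfiable then some string is always accepted. Otherwise every string is rejected with probability at least $1/2$. The {\it length} of the PCP is the number of bits in the string, and its {\it query complexity} is the number of bits read.

An ordinary proof for a circuit with $n$ inputs and gates lists their $n$ values. How much longer a locally checkable proof must be has been studied since the PCP theorem \cite{AS,ALMSS}. In this paper we settle the case of polylogarithmic query complexity: it is enough to append $o(n)$ bits to the ordinary proof. The following table compares this with the best earlier results known to us.

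\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Length & Queries & Reference\\
\hline\hline
$n(\log n)^{O(1)}$ & $(\log n)^{O(1)}$ & Ben-Sasson and Sudan \cite{BS}\\
\hline
$n(\log n)^{O(1)}$ & $O(1)$ & Dinur \cite{Din}\\
\hline
$O(n\log n)$ & $O(1)$ & Gay and Jeronimo \cite{GJ}\\
\hline
$O_\epsilon(n)$ & $n^\epsilon$ & Ben-Sasson et al.\ \cite{BKKMS} (nonuniform verifier)\\
\hline
$n+n/\log^c n$ & $(\log n)^{O(c)}$ & Corollary~\ref{circ}, any constant $c\ge1$\\
\hline
\end{tabular}
\end{center}

The exponent in our query complexity is large, and we have not optimized it. We do not obtain linear length with a constant number of queries. That problem remains open.

Our encoding can be viewed as a {\it dense tester} in the sense of Bshouty \cite{Bsh}. This is a family of maps from a large algebra to a small field such that a low degree polynomial that is nonzero at a point stays nonzero under most of the maps. Bshouty builds testers by lifting the elements of the algebra to functions of bounded degree on a curve and evaluating them at rational points. Our encoding similarly lifts the algebra $\FF^M$ of vectors indexed by a set $M$, with a configuration of lines in place of the curve. The resulting tester has an additional property. Once a short sketch of $a\in\FF^M$ is stored, the image of $a$ under any of the maps is obtained by interpolating along polylogarithmically many short lines.

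This property is used as follows. To check the wiring of a circuit one routes its values through a network with $O(\log n)$ layers, and encoding all the layers takes order $n\log n$ bits. But every layer is a rearrangement of the original values, so the verifier can read it from the ordinary proof. The prover therefore writes only the sketch of each layer, and the verifier computes the entries of the encoding that it needs. The certificates that the constraints hold would again be too long. We first ensure that few constraints are violated, and then certify only that a short hash of the constraints vanishes.

The closest earlier works are \cite{BKKMS}, which uses tensor products of algebraic geometry codes, and \cite{GJ}, which encodes the whole routed computation at constant overhead. If interaction is allowed, linear length was achieved in \cite{BCGRS}, and length approaching that of the witness in \cite{RR}. Tanner codes with Reed--Solomon constraints and a multiplication property are studied in \cite{DLZ,KT,Mult}. Dvir observed that a good code can have a generator matrix that is the sum of a sparse matrix and a low rank matrix \cite{GD}. We need a code of this kind that also supports multiplication and local testing.

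Several ingredients are borrowed. Our lines come from Wenger's graphs \cite{Wen}, with a Frobenius twist. The use of two commuting expanders, and the correction procedure in Lemma~\ref{ltc}, follow Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM}; see also Panteleev and Kalachev \cite{PK}. Routing is used as in \cite{PS}, and division by vanishing polynomials as in \cite{Alon,BS}. The hash is the syndrome of an expander code \cite{SS} on the Cayley graph of a small bias set in the style of \cite{AGHP}.

Section~\ref{prel} fixes the model and quotes the known results that we need. Section~\ref{test} builds the tester. Section~\ref{low} proves the lower bound. Section~\ref{con} states the main result, Theorem~\ref{main}, and constructs the verifier.

\section{Preliminary Definitions and Results}\label{prel}

This section defines our verifiers and records the two results on which the construction depends. Logarithms are to base $2$. Norms and inner products of real functions on a finite set are taken with respect to the uniform probability measure.

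\subsection{Verifiers}

Let $\varphi$ be a 3CNF formula with $n$ variables and $m\ge2$ clauses, each containing one, two or three literals. A {\it $(p,\nu,\delta)$-verifier} for $\varphi$ is a randomized algorithm that reads, nonadaptively, at most $\nu$ bits of a pair $(x,z)$. Here $x\in\{0,1\}^n$, and $z$ is a string of a prescribed length that is at most $p$. We require:
\begin{enumerate}
\item If $x$ satisfies $\varphi$ then, for some $z$, the pair $(x,z)$ is accepted with probability $1$.
\item If $(x,z)$ is accepted with probability greater than $1/2$ then $\varphi$ has a satisfying assignment that differs from $x$ in at most $\delta$ variables.
\end{enumerate}
Such a verifier gives a PCP of length at most $n+p$. It is also a PCP of proximity \cite{BGHSV} with a proof of at most $p$ bits.

\subsection{Bivariate Polynomials}

Let $\FF$ be a field with $Q$ elements. The {\it variable degree} of a polynomial is its largest degree in a single variable. A function on $\FF^2$ that has degree at most $d$ on every row and every column is a polynomial of variable degree at most $d$. Polishchuk and Spielman proved a robust form of this fact. See also \cite{BCIKS} for a corrected proof of their divisibility lemma.

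\begin{lemma}[\cite{PS}]\label{ps}
Let $f,f':\FF^2\to\FF$, where $f$ has degree at most $d$ on every row and $f'$ has degree at most $d$ on every column. If $\Pr[f\ne f']<\delta^2$ and $2\delta Q+2d<Q$, then some polynomial $p$ of variable degree at most $d$ satisfies $\Pr[p\ne f\mbox{ or }p\ne f']<2\delta^2$.
\end{lemma}

\begin{corollary}\label{agree}
Let $f,f'$ have degree at most $d\le Q/8$ on rows and on columns, respectively, and let $\eta=\Pr[f\ne f']$. There is a polynomial $p$ of variable degree at most $d$ such that the fraction of rows on which $p$ is not identical to $f$, plus the fraction of columns on which $p$ is not identical to $f'$, is at most $128\eta$.
\end{corollary}
\begin{proof}
The cases $\eta=0$ and $\eta\ge1/64$ are trivial. Otherwise apply Lemma~\ref{ps} with $\delta^2=2\eta$. Distinct univariate polynomials of degree at most $d$ differ on at least $7/8$ of $\FF$. So each of the two fractions is at most $32\eta/7$.
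\end{proof}

\subsection{Routing}

The next lemma is the rearrangeability of the Bene\v s network.

\begin{lemma}[\cite{Ben}]\label{benes}
Let $\Omega$ be an $\FF_2$-space of dimension $r$ with a given basis, and let $L=2r-1$. Every permutation of $\Omega$ is a composition $\pi_1\circ\cdots\circ\pi_L$ of permutations of the form
$$\pi_i(\omega)=\omega+\sigma_i(\omega)e_i,$$
where $e_i$ is a basis vector and $\sigma_i:\Omega\to\{0,1\}$. The decomposition can be found in time polynomial in $|\Omega|$.
\end{lemma}

\section{Locally Computable Testers}\label{test}

Here we construct the tester. We then give it a certificate of vanishing and a local test.

\subsection{Definition of a Locally Computable Tester}

Let $M$ be a finite set, and regard $\FF^M$ as an $\FF$-algebra under pointwise operations. Following \cite{Bsh}, a family $\mathcal L$ of linear maps $\FF^M\to\FF$ is a (linear, symmetric) {\it tester of density $\alpha$ for degree $d$} if, for every polynomial $F$ over $\FF$ of total degree at most $d$ and all $a_1,\ldots,a_k\in\FF^M$,
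$$F(a_1,\ldots,a_k)\ne0\ \Longrightarrow\ \Pr_{l\in\mathcal L}\left[F(l(a_1),\ldots,l(a_k))\ne0\right]\ge\alpha .$$
We call the tester {\it $(\epsilon,\nu)$-locally computable} if there is a linear map, the {\it sketch}, that sends $a\in\FF^M$ to at most $\epsilon|M|$ field elements, such that each $l(a)$ is a fixed linear combination of at most $\nu$ entries of $a$ and of its sketch.

For the rest of this section $\ell\ge1$ is an integer, $q\ge2^{14}\ell^2$ is a power of $2$, and
$$Q=q^2,\qquad \FF=\FF_Q,\qquad G=\FF^\ell,\qquad \Delta=q\ell^2\le 2^{-14}Q .$$
Fix an $\FF_2$-subspace $S\subset\FF$ of size $Q/64$, and a set $S'$ with $S\subset S'\subset \FF$ and $|S'|=|S|+\Delta$. Put
$$D=|S'|-1,\qquad M=G\times S^4,\qquad M'=G\times (S')^4,\qquad E=G\times\FF^4 .$$
Since $(1+y)^4-1\le15y$ for $0\le y\le1$, we have
\begin{equation}\label{sizes}
|E|=2^{24}|M|,\qquad |M'\setminus M|\le\frac{960\ell^2}{q}|M|,\qquad 4D+2\Delta\le \frac Q8 .
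\end{equation}

\begin{theorem}\label{tester}
There is a tester from $\FF^M$ to $\FF$ of density $1/2$ for degree $4$ that has $2^{24}|M|$ maps and is $(960\ell^2/q,\,Q^4)$-locally computable.
\end{theorem}

The next two subsections prove this theorem.

\subsection{Lines and Density}

Write a point of $E$ as $P=(g,s_1,s_2,s_3,s_4)$. For $y\in\FF$ let $w(y)=(y^q,y^{2q},\ldots,y^{\ell q})\in G$. The additive group of $\FF$ acts on $E$ in four ways:
\begin{align*}
T_1^cP&=(g+c\,w(s_2),\,s_1+c,\,s_2,\,s_3,\,s_4), & T_2^cP&=(g,\,s_1,\,s_2+c,\,s_3,\,s_4),\\
T_3^cP&=(g+c\,w(s_4),\,s_1,\,s_2,\,s_3+c,\,s_4), & T_4^cP&=(g,\,s_1,\,s_2,\,s_3,\,s_4+c).
\end{align*}
Each of $T_1,T_2$ commutes with each of $T_3,T_4$. All four commute with the translations of the coordinate $g$, which we write as $P\mapsto P+\gamma$ for $\gamma\in G$.

An {\it $i$-line} is an orbit of $T_i$. It has $Q$ points and is parametrized by $s_i$. Let $C(d)$ be the space of functions $E\to\FF$ whose restriction to every $i$-line is a polynomial of degree at most $d$ in $s_i$, for $i=1,2,3,4$. The product of a function in $C(d)$ and a function in $C(d')$ lies in $C(d+d')$. Every polynomial in $s_1,\ldots,s_4$ of variable degree at most $d$ lies in $C(d)$.

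A {\it left slice} of $E$ is obtained by fixing $(s_3,s_4)$, and a {\it right slice} by fixing $(s_1,s_2)$. Deleting the fixed coordinates identifies any slice with
$$E_0=G\times\FF^2 .$$
When $E_0$ is regarded as a subset of $E$, it is the left slice $s_3=s_4=0$. Let $M_0=G\times S^2$, and let $C_0(d)$ be the space of functions on $E_0$ of degree at most $d$ on its $1$-lines and $2$-lines. The restriction of a function in $C(d)$ to a slice of either kind lies in $C_0(d)$. The space $C_0(d)$ is invariant under translations by $G$.

Let $A_i$ be the operator on real functions that averages over $i$-lines. It is an orthogonal projection.

\begin{lemma}\label{expand} We have
\begin{enumerate}
\item For every nontrivial character $\chi$ of $G$, $\ 0\le\EE_{s_1,s_2}\chi(s_1w(s_2))\le\ell/Q$.
\item For every real function $\xi$ on $E_0$, $\ \|A_1A_2\xi-\EE\xi\|_2\le2^{-14}\|\xi\|_2$. The same holds for $A_2A_1$.
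\end{enumerate}
\end{lemma}
\begin{proof}
Write $\chi(g)=(-1)^{\Tr(\sum_jc_jg_j)}$, where $\Tr$ is the trace to $\FF_2$, and let $p(Y)=\sum_{j=1}^\ell c_jY^j$. Then
$$\chi(s_1w(s_2))=(-1)^{\Tr(s_1p(s_2^q))}.$$
If $\chi$ is nontrivial then $p$ is not constant, so $s_2\mapsto p(s_2^q)$ takes each value at most $\ell$ times. The expectation in {\it 1} equals $\Pr[p(s_2^q)=0]$, which proves {\it 1}.

The functions on $E_0$ form the orthogonal sum, over all $\chi$, of the spaces $\{\chi(g)\phi(s_1,s_2)\}$. Both projections preserve these spaces. For trivial $\chi$, the operator $A_1A_2$ takes the mean. For nontrivial $\chi$, the range of $A_2$ consists of the functions $\chi(g)\phi(s_1)$, and the range of $A_1$ consists of the functions $\chi(g+s_1w(s_2))\psi(s_2)$. Put $\widehat\phi(y)=\EE_{s}\phi(s)(-1)^{\Tr(sy)}$. By Cauchy--Schwarz and Parseval, the inner product of two such functions has absolute value
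$$\left|\EE_{s_2}\psi(s_2)\widehat\phi(p(s_2^q))\right|\le\|\psi\|_2\Big(\frac\ell Q\sum_y\widehat\phi(y)^2\Big)^{1/2}=\sqrt{\ell/Q}\,\|\psi\|_2\|\phi\|_2 .$$
So on this space the product of the projections has norm at most $\sqrt{\ell/Q}\le2^{-14}$.
\end{proof}

\begin{lemma}\label{dist}
A nonzero function in $C_0(Q/8)$ is nonzero on more than $3/4$ of $E_0$. A nonzero function in $C(Q/8)$ is nonzero on more than $1/2$ of $E$.
\end{lemma}
\begin{proof}
Let $\xi$ be the indicator of the support of a nonzero function in $C_0(Q/8)$, and let $\mu=\EE\xi$. Then $A_i\xi\ge\frac78\xi$ pointwise for $i=1,2$. By Lemma~\ref{expand},
$$\tfrac{49}{64}\mu\le\langle A_1\xi,A_2\xi\rangle\le\mu^2+2^{-14}\mu ,$$
and hence $\mu>3/4$.

A nonzero function in $C(Q/8)$ is therefore nonzero on more than $3/4$ of some left slice. So it has a nonzero restriction to more than $3/4$ of the right slices, and it is nonzero on more than $3/4$ of each of these.
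\end{proof}

\subsection{Lifting and Local Evaluation}

The following lemma is the reason for the exponent $q$ in the definition of $w$. It writes the indicator of a point of $G$, which has degree $Q-1$ in each coordinate, as a function of degree only $\Delta$ on lines.

\begin{lemma}\label{kernel}
There is a symmetric function $K:E\times E\to\FF$ such that
\begin{enumerate}
\item $K(\cdot,P')\in C(\Delta)$ for every $P'\in E$.
\item For every $s\in\FF^4$, $K((g,s),(g',s))$ is $1$ if $g=g'$ and is $0$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
For $1\le j\le\ell$ define
$$u_j(P)=g_j,\qquad v_j(P)=g_j^q+s_1^qs_2^j+s_3^qs_4^j ,$$
and put
$$K(P,P')=\prod_{j=1}^\ell\Big(1-\big(u_j(P)-u_j(P')\big)^{q-1}\big(v_j(P)-v_j(P')\big)^{q-1}\Big).$$
The map $T_1^c$ adds $(cs_2^{jq})^q=c^qs_2^j$ to $g_j^q$, and adds the same element to $s_1^qs_2^j$. The characteristic is $2$, so $v_j$ is constant on $1$-lines. Likewise it is constant on $3$-lines. On these lines $u_j$ has degree at most $1$. On $2$-lines and $4$-lines, $u_j$ is constant and $v_j$ has degree at most $j$. Each factor of $K(\cdot,P')$ thus has degree at most $q\ell$ on every line, which gives {\it 1}.

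If $P$ and $P'$ have the same $s$ then $v_j(P)-v_j(P')=(g_j-g'_j)^q$. The $j$th factor is then $1-(g_j-g_j')^{Q-1}$, which gives {\it 2}.
\end{proof}

For $y\in S^4$ let $\Lambda_y$ be the polynomial in four variables, of variable degree less than $|S|$, that is $1$ at $y$ and $0$ on the rest of $S^4$. For $a\in\FF^M$ define
$$\Enc(a)(g,s)=\sum_{(g',y)\in M}a(g',y)\,\Lambda_y(s)\,K((g,s),(g',y)).$$

\begin{lemma}\label{enc} We have
\begin{enumerate}
\item $\Enc(a)$ lies in $C(D)$ and agrees with $a$ on $M$.
\item There is a linear map $\Ext:\FF^{M'}\to\FF^E$ with the following properties. For every $F$, the function $\Ext(F)$ agrees with $F$ on $M'$. Each of its values is a fixed linear combination of at most $Q^4$ values of $F$. For every $f\in C(D)$, $\Ext(f|_{M'})=f$.
\end{enumerate}
The matrices of both maps can be computed in time polynomial in $|E|$.
\end{lemma}
\begin{proof}
Item {\it 1} follows from Lemma~\ref{kernel}, since $D=|S|-1+\Delta$.

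For {\it 2}, let $U_i$ be the set of points with $s_j\in S'$ for all $j>i$. Then $M'=U_0\subset U_1\subset\cdots\subset U_4=E$. The $i$-line through a point of $U_i$ meets $U_{i-1}$ in exactly $D+1$ points, namely those with $s_i\in S'$. Extend $F$ from $U_{i-1}$ to $U_i$ by interpolating a polynomial of degree at most $D$ on each such line, for $i=1,2,3,4$ in turn. Each final value depends on at most $(D+1)^4$ values of $F$. If $F=f|_{M'}$ with $f\in C(D)$, every step reproduces $f$.

The time bound is clear from these descriptions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tester}]
Take the maps $a\mapsto\Enc(a)(P)$ for $P\in E$. If $F$ has degree at most $4$ then $F(\Enc(a_1),\ldots,\Enc(a_k))$ lies in $C(4D)$ and equals $F(a_1,\ldots,a_k)$ on $M$. So the density follows from Lemma~\ref{dist}. The sketch of $a$ is the restriction of $\Enc(a)$ to $M'\setminus M$. The remaining claims follow from Lemma~\ref{enc} and (\ref{sizes}).
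\end{proof}

\subsection{Certificates of Vanishing}

Let $Z(Y)=\prod_{c\in S}(Y-c)$. In the next lemma the given function lives on a slice, but the quotients are defined on all of $E$, where we will be able to test them.

\begin{lemma}\label{divide}
If $H\in C_0(4D)$ vanishes on $M_0$, then there are $p_1,p_2\in C(Q/8)$ such that
$$H(P)=Z(s_1)p_1(P)+Z(s_2)p_2(P)\qquad\mbox{for all }P\in E_0 .$$
\end{lemma}
\begin{proof}
For $P\in E$ and $y=(y_1,y_2)\in\FF^2$ put
$$\Psi(P,y)=\sum_{g'\in G}K(P,(g',y_1,y_2,0,0))\,H(g',y_1,y_2).$$
Fix $P$. The summand, as a function of $(g',y_1,y_2)$, lies in $C_0(4D+\Delta)$. The set $G\times\FF\times\{y_2\}$ is a disjoint union of $1$-lines, each parametrized by $y_1$. Hence $\Psi(P,y)$ has degree at most $4D+\Delta$ in $y_1$. The $2$-lines give the same bound in $y_2$. So $\Psi(P,\cdot)$ is a polynomial of variable degree at most $4D+\Delta$.

The coefficients of this polynomial are fixed linear combinations of its values. As functions of $P$, they therefore lie in $C(\Delta)$. Divide by $Z(y_1)$, and divide the remainder by $Z(y_2)$:
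$$\Psi=Z(y_1)\Psi_1+Z(y_2)\Psi_2+\Psi_3 .$$
Division is linear and does not raise degrees. Thus $\Psi_1$ and $\Psi_2$ also have variable degree at most $4D+\Delta$ in $y$ and coefficients in $C(\Delta)$. The polynomial $\Psi_3(P,\cdot)$ has variable degree less than $|S|$. It vanishes on $S^2$ because $\Psi(P,\cdot)$ does, so it is zero.

For $P=(g,s_1,s_2,s_3,s_4)$ put $p_i(P)=\Psi_i(P,(s_1,s_2))$. Then $p_i\in C(4D+2\Delta)\subseteq C(Q/8)$. For $P\in E_0$, Lemma~\ref{kernel} gives $\Psi(P,(s_1,s_2))=H(P)$.
\end{proof}

\subsection{The Line Test}

The {\it line test of degree $d$} for $f:E\to\FF$ picks a uniform point of $E$ and checks that $f$ has degree at most $d$ on the four lines through it.

\begin{lemma}\label{ltc}
Let $d\le Q/8$. If the line test of degree $d$ rejects $f$ with probability $\eta$, then $f$ differs from some function in $C(d)$ on at most a $Q^8\eta$ fraction of $E$.
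\end{lemma}
\begin{proof}
We may assume $\eta<Q^{-8}$. In this proof $\{i,i'\}=\{1,2\}$ and $\{j,j'\}=\{3,4\}$. An {\it $(i,j)$-plane} is an orbit of the commuting actions $T_i$ and $T_j$. It is a $Q\times Q$ grid with coordinates $(s_i,s_j)$, whose rows and columns are $i$-lines and $j$-lines.

We maintain four functions $f_{ij}:E\to\FF$, where $f_{ij}$ is a polynomial of variable degree at most $d$ on each $(i,j)$-plane. Let $\xi_i$ be the indicator of the union of the $i$-lines on which $f_{i3}$ and $f_{i4}$ are not identical. Let $\xi_j$ be the indicator of the union of the $j$-lines on which $f_{1j}$ and $f_{2j}$ are not identical. Put
$$\Phi=\EE[\xi_1+\xi_2+\xi_3+\xi_4].$$

Initially $f_{ij}=f$ on the $(i,j)$-planes where $f$ has variable degree at most $d$, and $f_{ij}=0$ on the others. A plane of the second kind contains at least $Q$ points at which the test rejects. So $\Pr[f_{ij}\ne f]\le Q\eta$, and consequently $\Phi\le8Q^2\eta$.

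As long as possible, replace one $f_{ij}$ on one $(i,j)$-plane by another polynomial of variable degree at most $d$ so that $\Phi$ decreases. Such a step decreases $\Phi$ by at least $Q/|E|$ and changes at most $Q^2$ values. When the process stops,
\begin{equation}\label{stop}
\Phi\le8Q^2\eta,\qquad\Pr[f_{ij}\ne f]\le9Q^3\eta .
\end{equation}
It is enough to show that now $\Phi=0$, since then the four functions coincide and lie in $C(d)$.

Consider an $(i,j)$-plane. The function $f_{ij'}$ has degree at most $d$ on its $i$-lines, and $f_{i'j}$ has degree at most $d$ on its $j$-lines. Wherever $\xi_{i'}=\xi_{j'}=0$, both equal $f_{i'j'}$. Apply Corollary~\ref{agree} to these two functions. Replacing $f_{ij}$ on the plane by the resulting polynomial would affect only $\xi_i$ and $\xi_j$ on that plane, and it cannot decrease $\Phi$. Hence, pointwise on $E$,
\begin{equation}\label{minimal}
A_j\xi_i+A_i\xi_j=A_iA_j(\xi_i+\xi_j)\le128\,A_iA_j(\xi_{i'}+\xi_{j'}).
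\end{equation}

Let $Y$ be the largest of the eight norms $\|A_j\xi_i\|_2$ and $\|A_i\xi_j\|_2$. We have $A_iA_j\xi_{i'}=A_iA_{i'}(A_j\xi_{i'})$. A slice is a $Q^{-2}$ fraction of $E$, so the mean of the nonnegative function $A_j\xi_{i'}$ on any slice is at most $Q^2\Phi$. Lemma~\ref{expand}, applied on every left slice, gives
$$\|A_iA_j\xi_{i'}\|_2\le2^{-14}Y+Q^2\Phi .$$
The right slices give the same bound for $A_iA_j\xi_{j'}$. By (\ref{minimal}), $Y\le256(2^{-14}Y+Q^2\Phi)$, and so $Y\le2^9Q^2\Phi$.

On the other hand, every indicator $\xi$ satisfies $\|A_k\xi\|_2^2=\langle\xi,A_k\xi\rangle\ge\EE[\xi]/Q$ for each $k$. Hence $Y^2\ge\Phi/(4Q)$. If $\Phi>0$, the two bounds give $\Phi\ge2^{-20}Q^{-5}$. Then (\ref{stop}) and $Q\ge2^{28}$ give $\eta\ge2^{-23}Q^{-7}>Q^{-8}$, a contradiction.
\end{proof}

\section{Lower Bound}\label{low}

Before constructing the verifier, we show that shortening the extra string by a factor $t$ must cost $\Omega(t)$ queries. The proof is a standard union bound over proofs, as in \cite{GR}, applied to the following result of Ben-Sasson, Harsha and Raskhodnikova.

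\begin{lemma}[\cite{BHR}]\label{bhr}
There are a constant $\epsilon>0$ and, for infinitely many $n$, a 3CNF formula with $n$ variables and $O(n)$ clauses, with the following property. Any algorithm that accepts all satisfying assignments, and rejects with probability at least $3/4$ every string at distance more than $\epsilon n$ from all of them, reads $\Omega(n)$ bits.
\end{lemma}

\begin{theorem}\label{lower}
There is a constant $t_0$ such that, for the formulas of Lemma~\ref{bhr} and for $t_0\le t\le m$, every $(m/t,\nu,m/t)$-verifier has $\nu=\Omega(t)$.
\end{theorem}
\begin{proof}
Choose $t_0$ so that $m/t_0\le\epsilon n$, and let $p\le m/t$ be the length of $z$. Draw $p+2$ independent random strings for the verifier and read the bits of $x$ that they specify. Accept if some $z$ makes all $p+2$ runs accept. A satisfying assignment is always accepted. A string at distance more than $\epsilon n$ from every satisfying assignment is accepted with probability at most $2^p2^{-(p+2)}=1/4$. So $(p+2)\nu=\Omega(n)$, while $p+2\le3m/t=O(n/t)$.
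\end{proof}

\section{Construction of Short PCPs}\label{con}

We now come to the main result.

\begin{theorem}\label{main}
For every 3CNF formula $\varphi$ with $m$ clauses and every integer $1\le t\le m$, there is an
$$\left(\frac mt,\ (t\log m)^{O(1)},\ \frac mt\right)\mbox{-verifier}$$
for $\varphi$. The verifier is a single algorithm with input $(\varphi,t)$. It runs in polynomial time and uses $O(\log m)$ random bits. The implied constants are absolute.
\end{theorem}

By Theorem~\ref{lower}, for $t\ge\log m$ the query complexity is optimal up to the constant in the exponent.

\begin{corollary}\label{circ}
Let $c\ge1$ be a constant. Satisfiability of Boolean circuits of fan-in two, with $n$ inputs and gates in total, has a PCP of length at most $n+n/\log^cn$, with $(\log n)^{O(c)}$ nonadaptive queries and $O(\log n)$ random bits.
\end{corollary}
\begin{proof}
Take one variable for each input and each gate, at most four clauses for each gate, and one clause for the output. Repeat clauses until $m=5n$. Apply Theorem~\ref{main} with $t=\lceil5\log^cn\rceil$. For the finitely many $n$ with $t>m$, read the whole assignment.
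\end{proof}

In the same way, formulas with $n$ variables and $n(\log n)^{O(1)}$ clauses have PCPs of length $n+o(n)$ with polylogarithmic query complexity. The rest of the section proves Theorem~\ref{main}.

\subsection{Parameters}

Let $N=2^r$ satisfy $4m\le N<8m$, and let $L=2r-1$. Let $q$ be the least power of $2$ with
$$q\ge2^{14}\,t\,r^3 ,$$
and let $Q=q^2$. We will use $O(Q^{42})$ queries. If $N<Q^{13}$, the verifier reads all the variables that occur in $\varphi$ and needs no extra bits. So assume $N\ge Q^{13}$. Then we can write
$$N=b\cdot Q^\ell\cdot(Q/64)^4,\qquad \ell\ge1,\qquad Q^8\le b<Q^9,$$
where $b$ is a power of $2$. Since $\ell\log Q\le r$, we have $q\ge2^{14}\ell^2$, and Section~\ref{test} applies with these $q$ and $\ell$.

Let $B$ be an $\FF_2$-space with $b$ elements, and put
$$\Omega=B\times M=B\times G\times S\times S\times S\times S\ \subset\ B\times E .$$
This is an $\FF_2$-space with $N$ elements. Fix a basis of $\Omega$ in which each vector belongs to one of the six factors. The {\it blocks} of a function $f$ on $B\times E$, or on $\Omega$, are the functions $f(\beta,\cdot)$ for $\beta\in B$. We apply $\Enc$ and $\Ext$ block by block. Finally, put
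$$R=(L+1)\,b\,|S|^2,\qquad J=24R/Q^3 .$$
Then $Q^8$ divides $R$, and $R\le Q^{12}$.

\subsection{From the Formula to Equations on a Slice}

By repeating literals and clauses, assume that $\varphi$ has exactly $N/4$ clauses with exactly four literals each. Fix an $\FF_2$-subspace $W\subset G$ with four elements. Identify $\Omega$ with the set of occurrences of literals, in such a way that the clauses are the cosets of $W$. Let $\var(\omega)$ be the variable of the occurrence $\omega$, and let $a(\omega)\in\{0,1\}$ be the value of this variable that makes the literal true.

Let $\pi$ be a permutation of $\Omega$ whose cycles are the sets of occurrences of the individual variables. Write $\pi=\pi_1\circ\cdots\circ\pi_L$ as in Lemma~\ref{benes}. For an assignment $x$ and $0\le i\le L$ define
$$y^x_i(\omega)=x_{\var(\pi_1\circ\cdots\circ\pi_i(\omega))}.$$
Then $y_i^x=y_{i-1}^x\circ\pi_i$ and $y_L^x=y_0^x$. Each value of $y_i^x$ is one bit of $x$, at a position that the verifier can compute.

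Put $\widetilde a=\Enc(a)$ and $\widetilde\sigma_i=\Enc(\sigma_i)$. The verifier computes these without making queries. Given any functions $f_0,\ldots,f_{L-1}:B\times E\to\FF$, put $f_L=f_0$ and define, on $B\times E$,
\begin{align*}
\Gamma_0(\omega)&=\prod_{e\in W}\big(f_0(\omega+e)+\widetilde a(\omega+e)\big),\\
\Gamma_i(\omega)&=f_i(\omega)+f_{i-1}(\omega)+\widetilde\sigma_i(\omega)\big(f_{i-1}(\omega)+f_{i-1}(\omega+e_i)\big),\qquad1\le i\le L .
\end{align*}

For each $0\le i\le L$ we cut every set $\{\beta\}\times E$ into slices. We use right slices if $i\ge1$ and $e_i$ lies in the first or second factor $S$, and left slices otherwise. Exactly $b|S|^2$ of these slices meet $\Omega$, and each of them meets it in its copy of $M_0$. Restrict $\Gamma_i$ to these slices. Over all $i$, this gives $R$ functions
$$h_1,\ldots,h_R:E_0\to\FF .$$
Their values on $M_0$ are exactly the values of $\Gamma_0,\ldots,\Gamma_L$ on $\Omega$, each listed once.

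\begin{lemma}\label{arith} Let $x\in\{0,1\}^n$. We have
\begin{enumerate}
\item If $f_i=y_i^x$ on $\Omega$ for all $i$, then $\Gamma_1,\ldots,\Gamma_L$ vanish on $\Omega$. Moreover, for $\omega\in\Omega$, $\Gamma_0(\omega)=0$ if and only if $x$ satisfies the clause $\omega+W$.
\item If $\Gamma_0,\ldots,\Gamma_L$ vanish on $\Omega$, then $\varphi$ has a satisfying assignment that differs from $x$ in at most $|\{\omega\in\Omega:f_0(\omega)\ne y_0^x(\omega)\}|$ variables.
\item If all blocks of all the $f_i$ lie in $C(D)$, then $h_1,\ldots,h_R\in C_0(4D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\Omega$ we have $\widetilde a=a$ and $\Gamma_i=f_i+f_{i-1}\circ\pi_i$ for $i\ge1$. This gives {\it 1}.

Under the hypothesis of {\it 2}, $f_0=f_L=f_0\circ\pi$ on $\Omega$. So $f_0$ takes a single value on all the occurrences of a variable. Give the variable this value if it is $0$ or $1$, and leave all other variables as in $x$. Since $\Gamma_0$ vanishes, each clause contains an occurrence $\omega$ with $f_0(\omega)=a(\omega)$, and so it is satisfied. Each changed variable has an occurrence at which $f_0\ne y_0^x$.

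For {\it 3}, consider a translation by $e\in W$ or by $e_i$ that appears in $\Gamma_i$. By the choice of slices, it changes only $g$, or only $\beta$, or only a coordinate that is fixed on the slice. It therefore maps the slice to a slice of the same kind, and in the coordinates of $E_0$ it is a translation by an element of $G$, possibly zero. Thus each $h_\rho$ is a polynomial of degree at most $4$ in functions from $C_0(D)$.
\end{proof}

\subsection{Reducing the Number of Equations}

Applying Lemma~\ref{divide} to all $R$ functions would give too long a proof. The next lemma replaces them by $2J$ functions.

\begin{lemma}\label{hash}
One can compute in polynomial time $\gamma_1,\ldots,\gamma_R\in G$ and a $J\times R$ matrix $(c_{\tau\rho})$ over $\FF$ with the following property. For arbitrary $h_1,\ldots,h_R:E_0\to\FF$ put
\begin{equation}\label{H}
H_\tau(P)=\sum_{\rho=1}^Rc_{\tau\rho}h_\rho(P),\qquad H_{J+\tau}(P)=\sum_{\rho=1}^Rc_{\tau\rho}h_\rho(P+\gamma_\rho),\qquad1\le\tau\le J .
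\end{equation}
If $H_1,\ldots,H_{2J}$ vanish on $M_0$, then the number of pairs $(\rho,P)$ with $P\in M_0$ and $h_\rho(P)\ne0$ is either $0$ or at least $2Q^{-6}R|G|$.
\end{lemma}
\begin{proof}
Let $\theta=2Q^{-3}$. Take a Vandermonde matrix over $\FF_{Q^{12}}$ with $\theta R$ rows and $R$ distinct nodes, and expand every row into $12$ rows over $\FF$. This gives a $J\times R$ matrix in which any $\theta R$ columns are linearly independent.

Let the $\gamma_\rho$ run through the sums $\sum_{k=1}^4y_kw(y'_k)$, using each $(y,y')\in\FF^8$ exactly $R/Q^8$ times. By Lemma~\ref{expand}, every nontrivial character satisfies
$$\left|\EE_\rho\chi(\gamma_\rho)\right|\le(\ell/Q)^4\le Q^{-3}.$$
Consider the $R$-regular bipartite multigraph on two copies of $G$ in which the edge $(\rho,g)$ joins $g$ on the left to $g+\gamma_\rho$ on the right. Its nontrivial normalized singular values are at most $Q^{-3}$.

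Suppose that for some $s\in S^2$ the edge set $U=\{(\rho,g):h_\rho(g,s)\ne0\}$ is not empty. The equations $H_\tau(g,s)=0$ for $\tau\le J$ show that a left vertex that meets $U$ meets more than $\theta R$ of its edges. The equations for $\tau>J$ show the same for right vertices. On each side take the fraction of the vertices that meet $U$, and let $\alpha>0$ be the larger of the two. The expander mixing lemma gives
$$\theta\alpha\le\frac{|U|}{R|G|}\le\alpha^2+Q^{-3}\alpha .$$
Hence $\alpha\ge Q^{-3}$ and $|U|\ge2Q^{-6}R|G|$.
\end{proof}

\subsection{The Proof String and the Verifier}

The string $z$ consists of the following tables, with $\log Q$ bits for each field element:
\begin{enumerate}
\item For each $0\le i<L$, a function $z_i:B\times(M'\setminus M)\to\FF$.
\item For each $1\le\tau\le2J$, two functions $p_{\tau,1},p_{\tau,2}:E\to\FF$.
\end{enumerate}
Given $(x,z)$, let $F_i$ be the function on $B\times M'$ that equals $y_i^x$ on $\Omega$ and equals $z_i$ elsewhere. Put
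$$f_i=\Ext(F_i).$$
The functions $f_i$ are not stored. By Lemma~\ref{enc}, each of their values can be computed from at most $Q^4\log Q$ bits of $(x,z)$. For every $z$ we have $f_i=y_i^x$ on $\Omega$. From the $f_i$ define $\Gamma_i$ and $h_\rho$ as above, and define $H_\tau$ by (\ref{H}).

The {\it basic test} accepts if all of the following checks pass.
\begin{enumerate}
\item Pick a uniform $\omega\in\Omega$ and check that $x$ satisfies the clause $\omega+W$.
\item Pick a uniform point of $E$. At this point run the line test of degree $D$ on every block of every $f_i$, and the line test of degree $Q/8$ on every $p_{\tau,j}$.
\item Pick a uniform $P=(g,s_1,s_2)\in E_0$ and check, for every $\tau\le2J$, that
\begin{equation}\label{identity}
H_\tau(P)=Z(s_1)p_{\tau,1}(P)+Z(s_2)p_{\tau,2}(P).
\end{equation}
\end{enumerate}

\begin{lemma}\label{cost}
The string $z$ has at most $m/t$ bits. The basic test is nonadaptive, reads at most $Q^{19}$ bits, uses $O(\log m)$ random bits and runs in polynomial time.
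\end{lemma}
\begin{proof}
By (\ref{sizes}) and $\ell^2\log Q\le r^2$, the tables $z_i$ take at most
$$2r\cdot\frac{960\ell^2}{q}N\log Q\le\frac{1920\,r^3N}{q}$$
bits. Since $b|E|=2^{24}N$ and $|S|^2=2^{-12}Q^2$, the tables $p_{\tau,j}$ take
$$4J|E|\log Q=\frac{192\cdot2^{12}\,rN\log Q}{Q}\le\frac{64\,r^2N}{q}$$
bits. The total is less than $2^{11}r^3N/q<2^{14}r^3m/q\le m/t$.

Check 1 reads at most three bits. Check 2 uses $4Q(Lb+4J)$ values of the functions $f_i$ and $p_{\tau,j}$. Check 3 uses at most $8R+4J$ such values, because all the $H_\tau(P)$ are computed from the $2R$ elements $h_\rho(P)$ and $h_\rho(P+\gamma_\rho)$. Since $Lb,J\le R\le Q^{12}$, this is fewer than $Q^{14}$ values, and fewer than $Q^{19}$ bits in all.

The positions read depend only on $\varphi$, $t$ and the random choices. The sets $\Omega$, $E$ and $E_0$ have sizes that are powers of $2$ and are at most $N$. All the fields, tables and matrices involved have size polynomial in $N$ and can be computed in polynomial time.
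\end{proof}

\subsection{Completeness and Soundness}

\begin{lemma}\label{complete}
If $x$ satisfies $\varphi$, then for some $z$ the basic test always accepts.
\end{lemma}
\begin{proof}
Let $z_i$ be the restriction of $\Enc(y_i^x)$ to $B\times(M'\setminus M)$. By Lemma~\ref{enc}, $f_i=\Enc(y_i^x)$, and its blocks lie in $C(D)$. By Lemma~\ref{arith}, every $h_\rho$ lies in $C_0(4D)$ and vanishes on $M_0$. Both properties are preserved by translations by $G$ and by linear combinations, so they hold for every $H_\tau$. Take $p_{\tau,1}$ and $p_{\tau,2}$ from Lemma~\ref{divide}.
\end{proof}

\begin{lemma}\label{sound}
If the basic test rejects $(x,z)$ with probability less than $Q^{-23}$, then $\varphi$ has a satisfying assignment that differs from $x$ in at most $m/t$ variables.
\end{lemma}
\begin{proof}
Let $\epsilon=Q^{-15}$. By check 2 and Lemma~\ref{ltc}, we can change at most an $\epsilon$ fraction of each block of $f_i$ to obtain a function $f_i^*$ whose blocks lie in $C(D)$. In the same way we change at most an $\epsilon$ fraction of $p_{\tau,j}$ to obtain $p^*_{\tau,j}\in C(Q/8)$. Define $\Gamma_i^*$, $h_\rho^*$ and $H_\tau^*$ from the $f_i^*$.

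We first show that every $H^*_\tau$ vanishes on $M_0$. Fix $\tau$. Equation (\ref{identity}) involves at most $4R+2$ values of blocks of the $f_i$ and of the $p_{\tau,j}$. For uniform $P\in E_0$, each of these values is taken at a uniform point of a fixed slice. It therefore differs from its starred version with probability at most $Q^2\epsilon$. By check 3, the starred version of (\ref{identity}) fails with probability at most
$$Q^{-23}+(4R+2)Q^2\epsilon<\frac34 .$$
By Lemma~\ref{arith}, $H^*_\tau\in C_0(4D)$, while $Z(s_j)p^*_{\tau,j}\in C_0(Q/8+|S|)$ on $E_0$. So the difference of the two sides lies in $C_0(9Q/64)$. If it were not zero, the argument of Lemma~\ref{dist}, with $55/64$ in place of $7/8$, would make it nonzero on at least a $(55/64)^2-2^{-14}>1/2$ fraction of $E_0$. The failure probability displayed above is in fact at most $7/Q<1/2$. So the starred identity holds on all of $E_0$. Since $Z$ vanishes on $S$, the function $H_\tau^*$ vanishes on $M_0$.

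We next count the nonzero values of the $\Gamma_i^*$ on $\Omega$. Each $f_i^*$ differs from $f_i$ in at most $\epsilon b|E|$ places, so $\Gamma_i^*$ differs from $\Gamma_i$ in at most $4\epsilon b|E|$ places. By item {\it 1} of Lemma~\ref{arith}, $\Gamma_1,\ldots,\Gamma_L$ vanish on $\Omega$. By the same item and check 1, $\Gamma_0$ is nonzero at fewer than $Q^{-23}N\le\epsilon b|E|$ points of $\Omega$. Hence the number of pairs $(\rho,P)$ with $P\in M_0$ and $h^*_\rho(P)\ne0$ is at most
$$5\epsilon(L+1)b|E|\le5\epsilon\,Q^4R|G|<2Q^{-6}R|G| .$$
By Lemma~\ref{hash} there is no such pair. That is, all the $\Gamma_i^*$ vanish on $\Omega$.

Item {\it 2} of Lemma~\ref{arith}, applied to the $f_i^*$, now gives a satisfying assignment whose distance from $x$ is at most
$$\epsilon b|E|=2^{24}Q^{-15}N\le m/t .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Run the basic test $4Q^{23}$ times with pairwise independent random strings, and accept if every run accepts. Since $Q^{13}\le N$, this takes polynomial time and $O(\log m)$ random bits. By Lemma~\ref{cost}, the string $z$ has at most $m/t$ bits, and the number of queries is at most $4Q^{42}=(t\log m)^{O(1)}$.

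Completeness is Lemma~\ref{complete}. Suppose that no satisfying assignment is within distance $m/t$ of $x$. By Lemma~\ref{sound}, each run rejects with probability at least $Q^{-23}$, whatever $z$ is. By Chebyshev's inequality, all the runs accept with probability at most $1/4$.
\end{proof}

\end{document}
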